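# Efficient Randomness Amplification for General Weak Sources against No-Signaling Adversaries

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to turn a single weak random source into secret uniform bits with the help of untrusted devices. In the strongest form of this task, the source is an arbitrary $n$-bit string with min-entropy $k$. It may be correlated with the devices and is eventually made public, and the adversary is restricted only by the no-signaling principle. The only previous solution, due to Chung, Shi and Wu [CSW16], needs exponentially many devices. Even against quantum adversaries, the known protocol [CSW14] needs superpolynomially many devices to reach negligible error.

We give an efficient solution. For every $k$ above a constant, our protocol uses $O(n)$ devices, each queried once on one bit, and outputs $\Omega(k)$ bits with composable error $2^{-\Omega(k)}$. Any fixed violation of the CHSH inequality suffices. For $k\le 0.99n$, the number of such devices and the exponent of the error are both optimal up to constant factors. With more rounds, the protocol outputs any number $\ell$ of bits from $O(n+\ell)$ devices. We also prove that no constant number of quantum devices can handle min-entropy $o(n)$, even if they are queried adaptively and arbitrarily often.

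## 1 Introduction

*Randomness amplification* is the task of producing nearly perfect random bits from one imperfect source. No classical procedure can do this [SV86]. Colbeck and Renner [CR12] discovered that it becomes possible if the source is used to run Bell tests on separated devices, even when the devices are built by the adversary.

The task matters in cryptography, where it removes the need to trust a random number generator. It also matters in the foundations of physics, where it shows that a little unpredictability implies almost perfect unpredictability. For the second purpose one does not want to assume quantum theory, which has randomness among its postulates. One assumes only that separated devices cannot signal to each other.

**Definition 1.1 (Box).** Consider finitely many devices, where device $i$ takes an input $u_i$ and returns an output $a_i$, both from finite sets. A real function $P(a|u)$ is *no-signaling* if for every $i$ the sum $\sum_{a_i}P(a|u)$ does not depend on $u_i$. A *box* is a nonnegative no-signaling function. Its *mass* $\sum_aP(a|u)$ is independent of $u$, and the box is *normalized* if its mass is $1$.

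The source must be somewhat unpredictable to the devices, since otherwise they could replay prepared answers. This is the only assumption we place on it.

**Definition 1.2 (Weak source with devices).** An *$(n,k)$-system* is a family of boxes $P_x(a,z|u,w)$, indexed by $x\in\{0,1\}^n$, whose masses sum to $1$. Here $(u,a)$ belongs to the user's devices, and $(w,z)$ to one more device held by the adversary. The source $X$ equals $x$ with probability equal to the mass of $P_x$. Writing $P_x(a|u)=\sum_zP_x(a,z|u,w)$, we require
$$\sum_a\max_xP_x(a|u)\le2^{-k}\qquad\text{for every }u.$$

Thus the outputs of the user's devices on a fixed input do not allow one to guess $X$ with probability above $2^{-k}$. The adversary's device has arbitrary finite alphabets and may reveal $X$ completely.

**Definition 1.3 (Amplification protocol).** A one-round protocol computes inputs $u(x)$ and receives outputs $a$. As a deterministic function of $(x,a)$, it then either aborts or outputs $\kappa\in\{0,1\}^r$. Let $R(x,\kappa,z|w)$ be the sum of $P_x(a,z|u(x),w)$ over all $a$ that lead to output $\kappa$. The *soundness error* is the supremum, over all $(n,k)$-systems, of
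$$\frac12\sum_{x,\kappa}\max_w\sum_z\Big|R(x,\kappa,z|w)-2^{-r}\sum_{\kappa'}R(x,\kappa',z|w)\Big|.$$

This is the usual composable criterion [Mas09]. It is the best advantage in telling the real protocol from an ideal one, in which every output other than abort is replaced by a fresh uniform string. The distinguisher sees both the source and the output before it chooses $w$. The same definition applies to multi-round protocols, where inputs may depend on the outputs of devices queried earlier.

Most work on amplification concerns Santha–Vazirani (SV) sources, in which every bit is somewhat random given the previous ones. Colbeck and Renner handled SV sources of small bias, and Gallego et al. [GMT+13] handled any bias using many devices. Brandão et al. [BRG+16] and Ramanathan et al. [RBH+16] obtained noise-tolerant protocols with few devices, provided that the source stays secret forever. Public SV sources can be amplified with two devices if the adversary is quantum [KA17] or the bias is small [RBH21]. These results assume some form of independence between the source and the devices, which was partly relaxed in [WBG+16]. Block sources were studied in [BPPP14, Ram23].

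General weak sources are harder, because almost all of their bits may be fixed. Chung, Shi and Wu gave the first protocol for them against quantum adversaries [CSW14], and later one against no-signaling adversaries [CSW16]. Both protocols run a separate Bell experiment for each seed of an extractor. In the quantum case the number of devices grows polynomially with $1/\varepsilon$, where $\varepsilon$ is the error, so negligible error is out of reach in polynomial time. In the no-signaling case the number of devices is exponential. Kessler and Arnon-Friedman [KA17] compare these protocols and note that it is unclear how to decrease the number of devices. To our knowledge, it has remained open whether general weak sources can be amplified efficiently against no-signaling adversaries.

### 1.1 Our results

We resolve this problem. Our protocol can be built from any box that has one output bit which a no-signaling adversary cannot predict with certainty.

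**Definition 1.4.** Let $Q$ be a normalized box, $u^*$ an input, and $f$ a $\pm1$-valued function of the output. Define
$$G(Q,u^*,f)=\max\sum_af(a)\big(Q_+(a|u^*)-Q_-(a|u^*)\big),$$
where the maximum is over boxes $Q_+,Q_-$ with $Q_++Q_-=Q$. We call $Q$ *unpredictable* if $G(Q,u^*,f)<1$ for some $u^*$ and $f$.

An adversary's best probability of guessing $f(a)$ is $(1+G)/2$. Two normalized boxes are *$\eta$-close* if on every input their outputs have statistical distance at most $\eta$.

**Theorem 1.5.** *For every unpredictable box $Q$ there are constants $c,\eta,k_0>0$ such that for all $n\ge k\ge k_0$ there is a deterministic polynomial-time one-round protocol with the following properties.*

1. *It uses $O(n)$ copies of the devices of $Q$, queries each device once, and outputs at least $ck$ bits.*
2. *Its soundness error on $(n,k)$-systems is at most $2^{-ck}$.*
3. *If the copies behave independently and each is $\eta$-close to $Q$, then for every $x$ it aborts with probability $2^{-\Omega(n)}$.*

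In the CHSH game [CHSH69], two devices receive bits $u_1,u_2$ and answer $a_1,a_2\in\{\pm1\}$. They win if $a_1a_2=(-1)^{u_1u_2}$. On uniform inputs, classical devices win with probability at most $3/4$, and devices sharing an EPR pair can win with probability about $0.85$.

**Corollary 1.6.** *Theorem 1.5 applies to every box $Q$ that wins the CHSH game with probability greater than $3/4$.*

The threshold $3/4$ cannot be lowered, since classical devices attain it. Using several rounds, we can make the output as long as we like, at a constant number of devices per bit.

**Theorem 1.7.** *For every unpredictable $Q$, all $n\ge k$ with $k$ above a constant, and every $\ell\ge2$, there is a protocol with $O(n+\ell)$ devices and $O(\log\ell)$ rounds that runs in time $\mathrm{poly}(n,\ell)$ and outputs $\ell$ bits. Its soundness error is $2^{-\Omega(k)}$. It aborts with probability $2^{-\Omega(k)}$ on independent copies that are $\eta$-close to $Q$.*

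Our lower bounds apply to all deterministic interactive protocols, including those that reuse devices. We say a protocol is *broken at entropy $k$* if, for some source of min-entropy at least $k$ and some fixed deterministic non-communicating devices, it never aborts and its first output bit is constant.

**Theorem 1.8.** *Consider a protocol with an $n$-bit source and $t$ devices. Suppose that some non-communicating quantum devices, independent of the source, make it accept with probability at least $1/2$ when the source is uniform.*

1. *The protocol is broken at entropy $(n-2)/2^{t-1}$, whatever the number and length of its messages.*
2. *If each device is queried at most once and has alphabets of constant size, the protocol is broken at entropy $n-O(t)$.*
3. *For $k\le n-1$, its soundness error on sources of min-entropy $k$ is at least $2^{-k-2}$.*

Items 2 and 3 show that for $k\le0.99n$, the number of devices and the error exponent in Theorem 1.5 are optimal up to constant factors. Item 1 shows that the two-device protocols for SV sources have no constant-device analogue for general sources of sublinear entropy.

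**Remark 1.9.** Quantum devices, together with a source of conditional min-entropy $k$ given those devices, form an $(n,k)$-system. The adversary's inputs may include the optimal measurement for each pair $(x,\kappa)$. Hence Theorem 1.5 also gives trace-distance security against quantum adversaries, where it improves on [CSW14].

Table 1 compares our protocol with earlier ones.

| Protocol | Source | Adversary | Public source | Number of devices |
|---|---|---|---|---|
| [CR12, RBH21] | SV, small bias | no-signaling | yes | 2 |
| [GMT+13] | SV | no-signaling | yes | polynomial |
| [BRG+16, RBH+16] | SV | no-signaling | no | constant |
| [KA17] | SV | quantum | yes | 2 |
| [CSW14] | general | quantum | yes | grows as $\mathrm{poly}(1/\varepsilon)$ |
| [CSW16] | general | no-signaling | yes | exponential |
| This work | general | no-signaling | yes | $O(n)$, with $\varepsilon=2^{-\Omega(k)}$ |

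**Table 1.** Protocols for randomness amplification. Those with a constant number of devices reuse them.

## 2 Overview of the Construction and Techniques

This section is informal. Complete proofs start in Section 3.

### 2.1 A brief review of the protocols in [CSW14, CSW16]

These protocols apply a seeded extractor to $X$ with every possible seed. Each resulting row is the seed of a Bell test on its own set of devices, and the final output is the XOR of the outputs of all tests. The analysis finds a row that is close to uniform from the point of view of its devices. That test yields a secret bit, which makes the XOR secret.

The error of this argument is at least the distance of the row from uniform. That distance is in general no better than inverse polynomial in the number of rows. In the no-signaling setting there is a further loss, because the extractor must withstand side information held in a box.

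### 2.2 The new construction

#### 2.2.1 Sampling the seeds

We never argue that a row is close to uniform. We take a Bell test of *constant* size and use $X$ to sample $m=O(n)$ seeds $C_1(X),\dots,C_m(X)$ for it.

Suppose for a moment that the devices are independent of $X$. Then each copy of the test has a fixed small set of seeds on which it can be cheated. With a good sampler, only $O(1)$ values of $x$ hit these sets in many copies, and such a value occurs with probability $O(2^{-k})$. So the failure probability is governed by the entropy and not by the number of rows. This view of extractors as samplers is due to Zuckerman [Zuc97], and Li [Li15] used it to reduce the error of somewhere random sources.

#### 2.2.2 Devices that depend on the source

When the devices depend on $X$, so do the bad seeds. We cannot condition on a description of the box $P_x$, since that description may determine $x$. The entropy assumption covers only what can be learned by querying each device once.

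We therefore express cheating in terms of a single query. Using linear programming duality, we attach to each seed $\sigma$ a function $\Lambda_\sigma(u,a)$ whose pairing with any box equals the bias of the test's output. Such functions multiply across devices, as in the work of Masanes [Mas09], Hänggi, Renner and Wolf [HRW10], and Gallego et al. [GMT+13]. We construct them so that $|\Lambda_\sigma(u,a)|$ is small on average over $\sigma$ for *every* pair $(u,a)$.

Now imagine a *probe*, in which all devices are queried on random inputs unrelated to $X$. Give copy $j$ a score $Y_j$, proportional to $|\Lambda_{C_j(X)}|$ at the observed pair. For any set $I$ of copies, the bias of the XOR is essentially at most $\mathbb E\prod_{j\in I}Y_j$. Moreover, the result of the probe is a classical string, and given this string only $O(1)$ values of $x$ have a large average score. So the average score is small except with probability $O(2^{-k})$.

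#### 2.2.3 Choosing the set of copies

A single score can be as large as some constant $W>1$. If $I$ contains all copies, the exceptional event contributes $W^m2^{-k}$, which is useless when $k\ll n$. If $I$ is small and fixed, the adversary can make the seeds in $I$ constant.

We choose $I$ at random, of size a small constant times $k$. This choice is made only in the analysis. The average of $\prod_{j\in I}Y_j$ over $I$ is at most the $|I|$-th power of the average score, so the typical and exceptional events both contribute $2^{-\Omega(k)}$. Averaging products over random subsets is familiar from proofs of concentration bounds [SSS95, IK10]. Here it also lets us tolerate a constant fraction of failed tests and output many bits.

**Organization.** Section 3 collects the tools we use. Section 4 constructs the constant-size test, and Section 5 gives the protocol and its analysis. Section 6 proves the lower bounds. Section 7 lists open problems.

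## 3 Preliminaries

Logarithms are in base $2$, and $[m]=\{1,\dots,m\}$. We identify bit strings with vectors over $\mathbb F_2$.

### 3.1 Boxes and linear functionals

Three facts follow directly from Definition 1.1.

- **(F1)** Summing a box over the outputs of some devices gives a box on the remaining devices. It does not depend on the inputs of the summed devices.
- **(F2)** Fixing the inputs and outputs of some devices, without renormalizing, gives a box on the remaining devices.
- **(F3)** Several devices can be merged into one, whose input is an adaptive strategy for querying them and whose output is the transcript. The result is again a box. To check this, apply (F1) to the queries in reverse order.

For a real function $\Lambda(u,a)$, write $\langle\Lambda,P\rangle=\sum_{u,a}\Lambda(u,a)P(a|u)$, and let $|\Lambda|$ be its entrywise absolute value. We write $\Lambda\equiv\Lambda'$ if $\langle\Lambda,P\rangle=\langle\Lambda',P\rangle$ for every box $P$.

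**Lemma 3.1.** *Suppose the devices are split into groups, and $\Lambda_j\equiv\Lambda'_j$ on group $j$. Then $\bigotimes_j\Lambda_j\equiv\bigotimes_j\Lambda'_j$.*

*Proof.* Replace one factor at a time. For every fixing of the inputs and outputs outside group $j$, (F2) gives a box on group $j$, and $\Lambda_j$ and $\Lambda'_j$ agree on that box. ∎

### 3.2 Prerequisites from previous work

**Theorem 3.2 ([NN93]).** *For every constant $\epsilon>0$ and every $N$, one can compute in time $\mathrm{poly}(N)$ vectors $y_1,\dots,y_m\in\mathbb F_2^N$, with $m=O(N)$, such that $|\mathbb E_{j\in[m]}(-1)^{v\cdot y_j}|\le\epsilon$ for all $v\ne0$.*

We also use two classical inequalities.

- *Hoeffding's inequality.* A sum of at most $B$ independent variables, each in an interval of length $d$, exceeds its mean by more than $h$ with probability at most $\exp(-2h^2/(Bd^2))$.
- *Maclaurin's inequality.* If $Y_j\ge0$ for $j\in T$ and $I$ is a uniform $i$-element subset of $T$, then $\mathbb E_I\prod_{j\in I}Y_j\le(\mathbb E_{j\in T}Y_j)^i$.

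### 3.3 A sampler

The next lemma is a standard form of the Johnson bound.

**Lemma 3.3.** *Fix an integer $s\ge1$ and $\theta\in(0,1)$, and let $L=\lceil2^{s+1}/\theta^2\rceil$. For all $1\le r\le n$ there are an integer $m$ with $3n\le m=O(n)$, maps $C_1,\dots,C_m:\{0,1\}^n\to\{0,1\}^s$, and vectors $h_1,\dots,h_m\in\{0,1\}^r$, all computable in polynomial time, with the following properties.*

1. *For any functions $g_1,\dots,g_m:\{0,1\}^s\to[0,1]$, fewer than $L$ strings $x$ satisfy*
$$\mathbb E_j\,g_j(C_j(x))>\mathbb E_j\,\mathbb E_\sigma\,g_j(\sigma)+\theta .$$
2. *For every $\xi\ne0$, the set $T_\xi=\{j:\xi\cdot h_j=1\}$ has size at least $m/3$.*

*Proof.* Apply Theorem 3.2 with $N=n+s-1$ and $\epsilon=1/L$. Repeat the whole list if necessary so that $m\ge3n$. Let $h_j$ be the first $r$ coordinates of $y_j$. Then $|T_\xi|\ge(1-1/L)m/2\ge m/3$.

For $0\le i<s$, let $x^{(i)}\in\mathbb F_2^N$ be $x$ shifted by $i$ places and padded with zeros. Define $C_j(x)=(y_j\cdot x^{(i)})_{0\le i<s}$. If $\chi\in\{0,1\}^s$ and $x$ are nonzero, then $\sum_i\chi_ix^{(i)}\neq0$, because it is the coefficient vector of a product of two nonzero polynomials. Hence $|\mathbb E_j(-1)^{\chi\cdot C_j(x)}|\le1/L$.

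Suppose some set $\mathcal X$ of $L$ strings satisfies the inequality in item 1. Let $p_j(\chi)=\mathbb E_{x\in\mathcal X}(-1)^{\chi\cdot C_j(x)}$. Since $C_j$ is linear, for $\chi\neq0$ we have
$$\mathbb E_j\,p_j(\chi)^2=\mathbb E_{x,x'\in\mathcal X}\,\mathbb E_j(-1)^{\chi\cdot C_j(x+x')}\le2/L .$$
Expand each $g_j$ in the Fourier basis. By Parseval's identity, $\sum_\chi\hat g_j(\chi)^2\le1$. The Cauchy–Schwarz inequality now gives
$$\theta<\mathbb E_j\sum_{\chi\ne0}\hat g_j(\chi)\,p_j(\chi)\le\sqrt{2^{s+1}/L}\le\theta,$$
a contradiction. ∎

## 4 Bell Tests with Pointwise Certificates

Fix a normalized box $Q$ with joint input set $U$ and joint output set $A$. Fix $u^*$ and $f$, and put $G=G(Q,u^*,f)$. Let
$$\Phi(u,a)=f(a)\,\mathbf 1[u=u^*].$$
We start with the dual description of $G$, as in [HRW10].

**Lemma 4.1.** *$G$ is the minimum of $\langle|\Gamma|,Q\rangle$ over all $\Gamma\equiv\Phi$.*

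*Proof.* If $\Gamma\equiv\Phi$ and $Q=Q_++Q_-$, then
$$\langle\Phi,Q_+-Q_-\rangle=\langle\Gamma,Q_+-Q_-\rangle\le\langle|\Gamma|,Q\rangle .$$
It remains to show that equality is attained. Let $\mathcal N$ be the linear space of no-signaling functions. Through $Q_\pm=(Q\pm V)/2$, decompositions of $Q$ correspond to functions $V\in\mathcal N$ with $|V|\le Q$. So $G$ is the value of a feasible and bounded linear program. Dualizing the constraint $V\in\mathcal N$ gives
$$G=\min_{H\in\mathcal N^\perp}\ \max_{|V|\le Q}\langle\Phi+H,V\rangle=\min_{H\in\mathcal N^\perp}\langle|\Phi+H|,Q\rangle .$$
Finally, $\Phi+H\equiv\Phi$ for every $H\in\mathcal N^\perp$. ∎

For CHSH one can write down a suitable $\Gamma$ using the chaining argument of [BHK05].

**Lemma 4.2.** *If $Q$ wins the CHSH game with probability $\omega$, then $G\le4(1-\omega)$ for $u^*=(0,0)$ and $f(a)=a_1$.*

*Proof.* On the inputs $(0,0),(1,0),(1,1),(0,1)$, let $\Gamma$ be respectively
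$$\tfrac12(a_1-a_2),\qquad\tfrac12(a_2-a_1),\qquad\tfrac12(a_1+a_2),\qquad\tfrac12(a_1-a_2).$$
For any box $P$, the quantity $\sum_aa_iP(a|u)$ depends only on $u_i$. So all terms of $\langle\Gamma,P\rangle$ cancel except the two involving $a_1$ with $u_1=0$, and hence $\Gamma\equiv\Phi$. Also, $|\Gamma|$ is the indicator of losing the game. Thus $\langle|\Gamma|,Q\rangle=4(1-\omega)$, and Lemma 4.1 applies. ∎

In particular, Corollary 1.6 follows from Theorem 1.5. We now define the building block of our protocol.

**Definition 4.3.** An *$(\alpha,\eta)$-test* for $Q$ acts on a *block* of $B$ copies of the devices of $Q$. For each seed $\sigma\in\{0,1\}^s$ it specifies an input $u_\sigma\in U^B$ and a verdict $\varphi_\sigma:A^B\to\{-1,0,1\}$, where $0$ means failure. It must satisfy two conditions.

- **Completeness.** For every $\sigma$, independent copies that are $\eta$-close to $Q$ fail with probability at most $\alpha$.
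- **Certificate.** There are functions $\Lambda_\sigma$ on $U^B\times A^B$, and a distribution $\pi$ on $U^B$ with full support, such that
$$\langle\Lambda_\sigma,P\rangle=\sum_a\varphi_\sigma(a)P(a|u_\sigma)\quad\text{for every }\sigma\text{ and every box }P,\tag{1}$$
$$\mathbb E_\sigma|\Lambda_\sigma(u,a)|\le\alpha\,\pi(u)\quad\text{for every }(u,a).\tag{2}$$

**Lemma 4.4.** *If $G<1$, there is an $\eta>0$ such that $Q$ has an $(\alpha,\eta)$-test for every $\alpha>0$.*

*Proof.* Let $\delta=1-G\in(0,1]$. By Lemma 4.1, take $\Gamma\equiv\Phi$ with $\langle|\Gamma|,Q\rangle=G$. Fix a surjection from some $\{0,1\}^p$ onto $U$, and let $\nu$ be the image of the uniform distribution. Define
$$\tau(u)=\sum_a\frac{|\Gamma(u,a)|}{\nu(u)}\,Q(a|u),\qquad\Delta(u,a)=\frac{|\Gamma(u,a)|}{\nu(u)}-\tau(u).$$
Then $\sum_u\nu(u)\tau(u)=G$, and on every input $\Delta$ has mean zero under $Q$. Set
$$D=\max\{1,\max|\Delta|\},\qquad\eta=\frac{\delta}{16D},\qquad\lambda=\frac{\delta}{4D^2}.$$

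*The test.* The seed has $p+1$ bits for each of the $B$ copies. The first of these bits makes the copy either a *generating* copy or a *checking* copy. A generating copy receives $u^*$. A checking copy $i$ receives the input $v_i\sim\nu$ determined by its other $p$ bits. The block *passes* if
$$\sum_{i\text{ checking}}\Delta(v_i,a_i)\le\delta B/4 .$$
The verdict is $\prod_{i\text{ generating}}f(a_i)$ if the block passes, and $0$ otherwise.

*Completeness.* Fix $\sigma$. For copies that are $\eta$-close to $Q$, each term of the sum has mean at most $2D\eta=\delta/8$. By Hoeffding's inequality, the block fails with probability at most $\exp(-\delta^2B/(128D^2))$.

*The certificate.* Let $\Gamma'=(1-\lambda)\Phi+\lambda\Gamma$, so that $\Gamma'\equiv\Phi$. Define
$$\Lambda_\sigma(u,a)=\mathbf 1[a\text{ passes under }\sigma]\prod_{i\text{ generating}}\Gamma'(u_i,a_i)\prod_{i\text{ checking}}\mathbf 1[u_i=v_i].$$
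Passing depends only on the outputs of the checking copies. To get (1), fix the inputs and outputs of those copies and apply (F2) and Lemma 3.1 to the generating copies.

For (2), bound the indicator of passing by $\exp\big(\lambda\delta B/4-\lambda\sum_{i\text{ checking}}\Delta(v_i,a_i)\big)$. The seed bits of different copies are independent, so
$$\mathbb E_\sigma|\Lambda_\sigma(u,a)|\le e^{\lambda\delta B/4}\prod_{i=1}^B\frac{|\Gamma'(u_i,a_i)|+\nu(u_i)\,e^{-\lambda\Delta(u_i,a_i)}}2 .$$
We bound one factor, writing $(v,b)$ for $(u_i,a_i)$. We have
$$|\Gamma'(v,b)|\le(1-\lambda)\mathbf 1[v=u^*]+\lambda|\Gamma(v,b)| .$$
Since $\lambda D\le1$ and $e^{-y}\le1-y+y^2$ for $|y|\le1$, we also have
$$\nu(v)\,e^{-\lambda\Delta(v,b)}\le\nu(v)\big(1+\lambda\tau(v)+\lambda^2D^2\big)-\lambda|\Gamma(v,b)| .$$
When we add these bounds, the terms that depend on the output $b$ cancel. So the factor is at most
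$$\mu(v)=\tfrac12\Big((1-\lambda)\mathbf 1[v=u^*]+\nu(v)\big(1+\lambda\tau(v)+\lambda^2D^2\big)\Big).$$
The function $\mu$ is positive, and
$$\sum_v\mu(v)=1-\frac{\lambda\delta}2+\frac{\lambda^2D^2}2=1-\frac{3\lambda\delta}8 .$$
Let $\pi(u)$ be proportional to $\prod_i\mu(u_i)$. Then
$$\mathbb E_\sigma|\Lambda_\sigma(u,a)|\le e^{\lambda\delta B/4}\,(1-3\lambda\delta/8)^B\,\pi(u)\le e^{-\lambda\delta B/8}\,\pi(u).$$
Both conditions therefore hold once $B$ is large enough. ∎

## 5 The Protocol

Let $\alpha=1/384$ and fix an $(\alpha,\eta)$-test for $Q$, with seed length $s$. This is a finite object that depends only on $Q$. Let $W\ge1$ be a constant with $|\Lambda_\sigma(u,a)|\le W\pi(u)$ for all $\sigma,u,a$. We use Lemma 3.3 with
$$\theta=\frac\alpha W,\qquad r=\Big\lfloor\frac{k-\log L}{\log(8W)}\Big\rfloor ,$$
and we assume $k$ is large enough that $r\ge1$.

> **Algorithm 5.1** ($\mathsf{Amp}_{n,k}$).
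>
> **Input:** a string $x\in\{0,1\}^n$ and $m$ blocks of devices.
>
> **Output:** a string $K\in\{0,1\}^r$, or abort.
>
> 1. For each $j\in[m]$, run the test on block $j$ with seed $C_j(x)$. Let $\varphi_j\in\{-1,0,1\}$ be the verdict.
> 2. Let $F=\{j:\varphi_j=0\}$. If $|F|>m/192$, abort.
> 3. Otherwise accept, and output $K=\bigoplus_{j:\,\varphi_j=-1}h_j$.

Fix an $(n,k)$-system. From now on $u_j$ and $a_j$ denote the input and output of the whole block $j$. Note that $\varphi_j$ is a function of $(x,a_j)$. For a real function $\psi(x,a)$, define
$$\|\psi\|=\sum_x\max_w\sum_z\Big|\sum_a\psi(x,a)\,P_x(a,z|u(x),w)\Big| .$$
This quantity satisfies the triangle inequality. It is also at most the expectation of $|\psi|$ in a run of the protocol. For $\xi\in\{0,1\}^r$, let $\psi_\xi=\mathbf 1[\text{accept}]\cdot(-1)^{\xi\cdot K}$.

The first step is the usual XOR lemma.

**Claim 5.2.** *The error in Definition 1.3 is at most $\frac12\sum_{\xi\ne0}\|\psi_\xi\|$.*

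*Proof.* For every $\kappa$,
$$\mathbf 1[\text{accept}]\big(\mathbf 1[K=\kappa]-2^{-r}\big)=2^{-r}\sum_{\xi\ne0}(-1)^{\xi\cdot\kappa}\psi_\xi .$$
The error is half the sum over $\kappa$ of $\|\cdot\|$ applied to the left side. Now use the triangle inequality. ∎

Next we define the *probe*. Choose $u=(u_1,\dots,u_m)$ according to $\pi^m$, and then choose $(x,a)$ with probability $P_x(a|u)$. The *score* of block $j$ is
$$Y_j=\frac{|\Lambda_{C_j(x)}(u_j,a_j)|}{\pi(u_j)}\in[0,W].$$
Probabilities and expectations involving the scores refer to this experiment. The following lemma is the only place where we use the entropy of the source.

**Lemma 5.3.** $\Pr\big[\frac1m\sum_jY_j>2\alpha\big]\le L\,2^{-k}$.

*Proof.* Fix $(u,a)$ and let $g_j(\sigma)=|\Lambda_\sigma(u_j,a_j)|/(W\pi(u_j))$. These functions take values in $[0,1]$, and by (2) each has mean at most $\theta$. The event in the lemma says that $\mathbb E_j\,g_j(C_j(x))>2\theta$. By Lemma 3.3, this holds for fewer than $L$ strings $x$. Hence the event has probability at most
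$$\sum_u\pi^m(u)\sum_aL\max_xP_x(a|u)\le L\,2^{-k}.\qquad∎$$

We now connect the real run to the probe.

**Lemma 5.4.** *Let $I\subseteq[m]$, and let $\rho(x,a)\in[-1,1]$ be a function that does not depend on $(a_j)_{j\in I}$. Then*
$$\Big\|\rho\prod_{j\in I}\varphi_j\Big\|\le\mathbb E\prod_{j\in I}Y_j .$$

*Proof.* Let $J=[m]\setminus I$ and $\Lambda^x=\bigotimes_{j\in I}\Lambda_{C_j(x)}$. Fix $x$ and $w$. By (F2), for each $(a_J,z)$ the function
$$P^{a_J,z}(a_I|u_I)=P_x\big(a_I,a_J,z\,\big|\,u_I,u_J(x),w\big)$$
is a box on the blocks in $I$. By (1) and Lemma 3.1,
$$\sum_{a_I}\Big(\prod_{j\in I}\varphi_j\Big)P^{a_J,z}\big(a_I|u_I(x)\big)=\langle\Lambda^x,P^{a_J,z}\rangle .$$
Since $\rho$ depends only on $(x,a_J)$ and $|\rho|\le1$, it follows that
$$\sum_z\Big|\sum_a\rho\prod_{j\in I}\varphi_j\cdot P_x(a,z|u(x),w)\Big|\le\sum_{a_J,z}\langle|\Lambda^x|,P^{a_J,z}\rangle=\sum_{u_I,a_I}|\Lambda^x(u_I,a_I)|\,P_x(a_I|u_I).$$
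The last step uses (F1), and its result does not depend on $w$. By (F1) again, the sum of the right side over $x$ equals $\mathbb E\prod_{j\in I}Y_j$. ∎

We can now prove the main estimate.

**Lemma 5.5.** *For every $\xi\ne0$ we have $\|\psi_\xi\|\le2\cdot4^{-r}+(2W)^rL\,2^{-k}$.*

*Proof.* Let $T=T_\xi$, so that $|T|\ge m/3\ge r$. When the protocol accepts, $(-1)^{\xi\cdot K}=\prod_{j\in T\setminus F}\varphi_j$.

For any $S\subseteq T$ of size $r$, split $\psi_\xi$ according to which blocks of $S$ pass:
$$\psi_\xi=\psi_\xi\,\mathbf 1\big[|S\cap F|>r/2\big]+\sum_{I\subseteq S,\ |I|\ge r/2}\psi_\xi\,\mathbf 1[S\setminus F=I].$$
The term indexed by $I$ equals $\rho\prod_{j\in I}\varphi_j$, where
$$\rho=\mathbf 1[S\setminus I\subseteq F]\cdot\mathbf 1\big[|F\setminus I|\le m/192\big]\cdot\prod_{j\in T\setminus(I\cup F)}\varphi_j .$$
Indeed, both expressions vanish if some block in $I$ fails, and otherwise $F\setminus I=F$ and they agree. The function $\rho$ involves only blocks outside $I$, so Lemma 5.4 applies. We obtain
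$$\|\psi_\xi\|\le p_S+\mathbb E\sum_{I\subseteq S,\ |I|\ge r/2}\ \prod_{j\in I}Y_j,\tag{3}$$
where $p_S$ is the probability that a real run accepts and has $|S\cap F|>r/2$.

The left side of (3) does not depend on $S$. We average the right side over a uniform $r$-element subset $S$ of $T$.

*The first term.* In an accepting run, $|F|\le m/192\le|T|/64$. Fix such a run and draw the elements of $S$ one at a time. Any specified $\lceil r/2\rceil$ draws all land in $F$ with probability at most $64^{-r/2}$. A union bound gives
$$\mathbb E_S\,p_S\le2^r\cdot8^{-r}=4^{-r}.$$

*The second term.* Fix an outcome of the probe and let $\bar Y=\mathbb E_{j\in T}Y_j$. A uniform $i$-element subset of $S$ is a uniform $i$-element subset of $T$. By Maclaurin's inequality,
$$\mathbb E_S\sum_{I\subseteq S,\ |I|\ge r/2}\ \prod_{j\in I}Y_j\le\sum_{r/2\le i\le r}\binom ri\bar Y^{\,i}.$$
The right side is always at most $(2W)^r$. If $\frac1m\sum_jY_j\le2\alpha$, then $\bar Y\le6\alpha=1/64$, and the right side is at most $2^r\cdot64^{-r/2}=4^{-r}$. By Lemma 5.3, its expectation is at most $4^{-r}+(2W)^rL\,2^{-k}$.

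Adding the two bounds proves the lemma. ∎

**Proof of Theorem 1.5.** The protocol uses $mB=O(n)$ copies of the devices of $Q$ and runs in polynomial time. By Claim 5.2 and Lemma 5.5, its soundness error is at most
$$2^{-r}+\tfrac12(4W)^rL\,2^{-k}\le2^{1-r},$$
where we used $(8W)^rL\le2^k$. Let $c=1/(2\log(8W))$. For $k$ above a suitable constant $k_0$ we have $r-1\ge ck$, which gives items 1 and 2.

For item 3, fix $x$. The blocks fail independently, each with probability at most $1/384$. By Hoeffding's inequality, more than $m/192$ of them fail with probability at most $\exp(-2m/384^2)=2^{-\Omega(n)}$. ∎

To get a longer output, we feed the result of each round to fresh devices.

**Proof of Theorem 1.7.** Assume $ck\ge k_0$. Let $\ell_1=\lceil ck\rceil$ and $\ell_{i+1}=2\ell_i$.

In round $1$, run $\mathsf{Amp}_{n,k}$ on $X$ and let $K_1$ be the first $\ell_1$ output bits. In round $i+1$, run $\lceil2/c\rceil$ executions of $\mathsf{Amp}_{\ell_i,\ell_i}$, all with source $K_i$ and each on fresh devices. Let $K_{i+1}$ be the first $\ell_{i+1}$ bits of their concatenated outputs. Stop when $\ell_i\ge\ell$, and output $\ell$ bits of $K_i$. Abort if any execution aborts.

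The lengths grow geometrically, so there are $O(\log\ell)$ rounds and $O(n+\ell)$ devices. Honest devices abort with probability at most $2^{-\Omega(n)}+\sum_i\lceil 2/c\rceil2^{-\Omega(\ell_i)}=2^{-\Omega(k)}$.

For soundness, number the executions $1,\dots,M$ in order. Let $H_q$ be the experiment in which the outputs of the first $q$ executions, when they accept, are replaced by fresh uniform strings. Thus $H_0$ is the real protocol.

Suppose execution $q$ belongs to round $i+1$. In both $H_{q-1}$ and $H_q$, its source $K_i$ is a fresh uniform string, which we may sample at the start. By no-signaling we may also run execution $q$ first, and discard its result if an earlier execution turns out to abort.

Use (F3) to merge all other devices, including the adversary's, into a single device that also reveals $X$ and whose strategy may depend on $X$. With $K_i$ as the source, this is an $(\ell_i,\ell_i)$-system, because $K_i$ is independent of all devices. A distinguisher for execution $q$ sees $K_i$ and the output of that execution. It can therefore simulate the rest of the experiment with one query to the merged device. By Theorem 1.5, $H_{q-1}$ and $H_q$ can be distinguished with advantage at most $2^{-c\ell_i}$.

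The same argument with source $X$ gives advantage at most $2^{-ck}$ for $q=1$. So the advantage between $H_0$ and $H_M$ is at most
$$\varepsilon=2^{-ck}+\lceil2/c\rceil\sum_i2^{-c\ell_i}=2^{-\Omega(k)}.$$
Replacing the final output by a fresh uniform string turns $H_0$ into the ideal protocol and leaves $H_M$ unchanged. So the ideal protocol is also within $\varepsilon$ of $H_M$, and the soundness error is at most $2\varepsilon$. ∎

## 6 Lower Bounds

In this section a protocol may repeatedly choose a device and a question, as a function of $x$ and all earlier answers. We assume only that the alphabets and the number of steps are finite.

An *execution* $e$ is a string $x$ together with a complete transcript that the protocol can produce on $x$. Let $p(e)$ be the probability of that transcript on input $x$ with the honest quantum devices. By the hypothesis of Theorem 1.8, there is a bit value such that the set $\mathcal E$ of accepting executions with that first output bit satisfies
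$$\sum_{e\in\mathcal E}p(e)\ge2^{n-2}.\tag{4}$$

The *view* of a device is its sequence of questions and answers, followed by an end marker that we regard as one more question. The string $x$ and the $t$ views determine the execution. Two views *conflict* if the first place where they differ is an answer. Two executions *conflict* if the views of some device conflict. Otherwise they are *compatible*.

**Claim 6.1.** *If $\mathcal E$ contains $N$ pairwise compatible executions, the protocol is broken at entropy $\log N$.*

*Proof.* Program each device to answer as in these executions whenever its view so far occurs in one of them. Compatibility makes this rule unambiguous. By induction on the steps, the protocol reproduces each of the $N$ executions when run on its string $x$. In particular the $N$ strings are distinct. Let the source be uniform on them. ∎

The next claim is a sequential form of the local orthogonality principle [FSA+13].

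**Claim 6.2.** *For any set of pairwise conflicting executions, the sum of $p(e)$ is at most $1$.*

*Proof.* By adding ancillas, we may assume that the devices start in a pure state $|\Psi\rangle$ and answer as follows. On its $d$-th question, a device applies a unitary, determined by its view so far, to its memory and a fresh $d$-th answer register. It then measures that register.

For a view $v$ of device $i$ with answers $a_1,\dots,a_d$, let $V_v$ be the product of the corresponding unitaries. Define the projector
$$\Pi^i_v=V_v^\dagger\,\big(|a_1\cdots a_d\rangle\langle a_1\cdots a_d|\otimes\mathrm{Id}\big)\,V_v ,$$
and define it in the same way for prefixes of views that end in an answer.

Later unitaries do not act on earlier answer registers. So the range of $\Pi^i_v$ lies in the range of the projector of each such prefix of $v$. Two prefixes that differ only in their last answer have orthogonal projectors. Hence conflicting views have orthogonal projectors.

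An execution $e$ with views $v_1,\dots,v_t$ has $p(e)=\langle\Psi|\Pi_e|\Psi\rangle$, where $\Pi_e=\bigotimes_i\Pi^i_{v_i}$. For pairwise conflicting executions, the projectors $\Pi_e$ are pairwise orthogonal, so their sum is at most the identity. ∎

**Proof of Theorem 1.8.**

*Item 1.* We use the standard coloring of a union of comparability graphs (see [DT02]). Order the questions linearly. For two views, write $v\prec v'$ if they first differ at a question and the question in $v$ is smaller.

This relation is transitive. To see this, suppose $v\prec v'\prec v''$ and consider the earlier of the two places of first difference. That place is a question, $v$ and $v''$ agree before it, and $v$ has the smaller question there.

Each $d\in\{+,-\}^t$ with $d_1=+$ defines a partial order on $\mathcal E$. We compare tuples of views coordinatewise, using $\preceq$ where $d_i=+$ and its reverse where $d_i=-$. Executions with identical tuples of views are ordered by $x$. A chain in any of these $2^{t-1}$ orders is pairwise compatible. Conversely, any two compatible executions are comparable in at least one of the orders.

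Let $N$ be the largest size of a pairwise compatible subset of $\mathcal E$. Label each execution by the length of the longest chain ending at it, in each of the orders. There are at most $N^{2^{t-1}}$ labels. Two distinct executions with the same label are incomparable in every order, so they conflict. By Claim 6.2 and (4),
$$2^{n-2}\le N^{2^{t-1}}.$$
Claim 6.1 now gives item 1.

*Item 2.* The tuple of views takes only $2^{O(t)}$ values, while $|\mathcal E|\ge2^{n-2}$ by (4). So some $2^{n-O(t)}$ executions in $\mathcal E$ have identical views. They are pairwise compatible, and Claim 6.1 applies.

*Item 3.* Fix one accepting execution, with string $x_0$, and program deterministic devices to replay it. Let $X$ equal $x_0$ with probability $2^{-k-1}$, and be uniform otherwise. Since $k\le n-1$, this source has min-entropy at least $k$. When $X=x_0$, the protocol accepts with a fixed output. This contributes at least $2^{-k-1}\cdot\frac12$ to the error. ∎

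## 7 Conclusions and Open Problems

We showed that any weak source can be amplified efficiently against no-signaling adversaries, with linearly many devices, exponentially small error, and any fixed CHSH violation. We did not optimize the constants, and they are far from practical.

Our security proof requires all devices to be mutually no-signaling. If devices may be reused or may take long inputs, we know only that the number needed lies between $\Omega(\log(n/k))$ and $O(n)$. Closing this gap is the main question we leave open. The memory attacks of [AT12] suggest that reusing devices will be difficult against no-signaling adversaries.

It would also be interesting to obtain $\Omega(n)$ output bits in a single round when $k\ll n$. A further question is whether Theorem 1.5 extends to boxes whose full output is unpredictable although each Boolean function of it can be predicted.
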